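\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, stmaryrd, fullpage}

\newtheorem{theorem}{Theorem}[subsection]
\numberwithin{equation}{theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\def\AAA{\mathbb{A}}
\def\FF{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\gothB}{\mathfrak{B}}
\newcommand{\gothX}{\mathfrak{X}}
\newcommand{\del}{\partial}
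\DeclareMathOperator{\divisor}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{The Lefschetz extension theorem for wildly ramified covers
and overconvergent $F$-isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective variety of dimension at least $3$ over a perfect
field of positive characteristic, let $D$ be an effective divisor, and let $Y$ be
a smooth divisor such that $Y-D$ is ample. We prove that every finite \'etale
cover of $Y \setminus D$ with ramification bounded by $D$ extends to
$X \setminus D$. No normal crossings or transversality hypothesis is needed.
The ramification of the extension is bounded by $(1+\epsilon)D$, where
$\epsilon$ tends to $0$ as $Y$ becomes more ample. We show that this error term
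cannot be removed, so the Lefschetz isomorphism of Kerz and Saito for
fundamental groups with modulus fails before abelianization. In bounded rank
the error disappears for $Y$ sufficiently ample. Restriction to $Y$ is then an
equivalence for $\ell$-adic local systems and, over a finite field, for
semisimple overconvergent $F$-isocrystals. The proof measures ramification by
the radius of convergence of Taylor series, and uses these series to extend a
cover to a formal neighborhood of $Y$ in a modification of $X$.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the Lefschetz theorem for coefficient objects on open
varieties in characteristic $p>0$. For a smooth projective variety $X$ of
dimension at least $3$ and a smooth ample divisor $Y$, Grothendieck proved
that $X$ and $Y$ have the same finite \'etale covers \cite{sga2}. His theorem
has two halves: a cover of $X$ is determined by its restriction to $Y$, and every
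cover of $Y$ extends to $X$. Our goal is the second half for objects which are
wildly ramified along a divisor $D$.

The tame case was treated by Esnault and Kindler \cite{esnault-kindler}, and
the abelian wild case by Kerz and Saito \cite{kerz-saito}, both under normal
crossings and transversality hypotheses. Esnault and Kindler raised the problem
of finding Lefschetz theorems for a nonabelian fundamental group with bounded
ramification. Later work on wild ramification has addressed the first half,
through a question of Deligne on the preservation of monodromy groups; see
Esnault and Srinivas \cite{esnault-srinivas} and Hu and Teyssier
\cite{hu-teyssier}. We know of no earlier extension theorem for nonabelian
wildly ramified covers.

For overconvergent $F$-isocrystals, the basic tool for handling wild
ramification is Kedlaya's semistable reduction theorem \cite{kedlaya-part4},
which makes a given isocrystal logarithmic after an alteration. It leads to
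the Lefschetz theorem of Abe and Esnault \cite{abe-esnault}, in which one
restricts a given isocrystal to a suitable curve. It does not directly help with
the extension problem, because an alteration of $Y$ need not extend to $X$. We
use instead another idea which is central to \cite{kedlaya-part4}: wild
ramification can be read off from the radius of convergence of Taylor series.

We prove that covers and local systems on $Y \setminus D$, of any rank and with
ramification bounded by $D$, extend to $X \setminus D$ as soon as $Y-D$ is
ample. We also determine, up to a constant factor, how much the ramification can
grow in the process. The precise statements are in \S~\ref{subsec:statements}.
The \'etale results hold over any perfect field. The result for isocrystals is
less complete: we obtain it only for semisimple objects over a finite field.

\subsection{Extension along a dilatation}

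Let $y$ and $f$ be local equations for $Y$ and $D$. A cover of $Y \setminus D$
extends uniquely to the formal neighborhood of $Y \setminus D$ in $X$. In the
wild case this formal cover acquires poles along $D$ whose order grows with
the order of the neighborhood. There is then no evident coherent sheaf to which
Grothendieck's existence theorem could be applied.

If the ramification is bounded by $D$, the Taylor series of the functions on
the cover converge on polydiscs of radius $|f|$. The cover therefore extends
canonically to the region $|y| < |f|$. In algebraic terms, this region is the
formal neighborhood of the strict transform of $Y$ in the blowup of $Y \cap D$.
The normal bundle of the strict transform is $\calO(Y-D)|_Y$, which is ample,
so the existence theorem applies there. The use of dilatations to express
bounds on ramification is due to Abbes and Saito \cite{abbes-saito, saito}.

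\subsection{Growth of the conductor}

The strict transforms of $Y$ and $D$ are disjoint, so the construction gives no
immediate information about ramification along $D$. We recover this information
from the negativity of the strict transform of $D$, with a small loss.

The loss really occurs. For $X = \PP^n$ and $D$ three times a hyperplane, every
smooth hypersurface of degree at least $5$ defined over a finite field carries
a cover which is bounded by $D$ but has no extension bounded by $D$. Thus the
literal nonabelian analogue of the theorem of Kerz and Saito is false. For
local systems of bounded rank, on the other hand, the Hasse--Arf theorem rules
out a very small loss, and we get an equivalence of categories.

\subsection{Structure of the paper}

In Section~\ref{sec:prelim}, we define conductors using Taylor series, compare
them with classical ramification breaks on curves, and state the main theorems.

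In Section~\ref{sec:extension}, we construct the extension of a cover, first
formally and then algebraically.

In Section~\ref{sec:ramification}, we bound the ramification of the extension,
and show by an example that the bound has the correct order of magnitude.

In Section~\ref{sec:isocrystals}, we transfer the results to overconvergent
$F$-isocrystals by means of companions.

In the Appendix, we discuss the hypotheses that we have not been able to remove.

\setcounter{theorem}{0}
\begin{notation}
Throughout, $k$ is a perfect field of characteristic $p>0$ with algebraic
closure $\overline{k}$, and $\ell$ is a prime other than $p$. Base points of
fundamental groups are suppressed.

By \emph{coordinates} on a smooth $k$-variety, we mean functions
$t = (t_1,\dots,t_n)$ defining an \'etale map to $\AAA^n_k$. They determine a
\emph{Taylor homomorphism}
\[
\tau: \calO \to \calO\llbracket h_1,\dots,h_n \rrbracket, \qquad
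\tau(a) = \sum_I (\del^{[I]} a)\, h^I,
\]
the unique $k$-algebra homomorphism which lifts the identity and sends $t$ to
$t+h$. The $\del^{[I]}$ with $|I| \leq N$ form a basis of the differential
operators of order at most $N$. Both $\tau$ and the differential operators
extend uniquely to any \'etale $\calO$-algebra.
\end{notation}

\section{Preliminaries}
\label{sec:prelim}

We begin with the ramification theory that we need. The conductor used here is
a version of the nonlogarithmic conductor of \cite{abbes-saito}, and
\S\S~\ref{subsec:conductors} and~\ref{subsec:curves} contain nothing
essentially new. Compare \cite{saito, hu} for restriction to curves, and
\cite{kedlaya-swan, xiao} for the relation with radii of convergence. We give
direct proofs, so that no comparison with those theories is required.

\subsection{Conductors}
\label{subsec:conductors}

\begin{hypothesis}
Through the end of \S~\ref{subsec:coefficients}, let $S$ be a smooth connected
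$k$-variety and let $\Delta = \sum_Z m_Z Z$ be an effective divisor, with $Z$
running over its components. A \emph{cover} is a finite \'etale morphism
$V \to S \setminus \Delta$. Write $\calA_V$ for the integral closure of
$\calO_S$ in $V$; it is a reflexive coherent $\calO_S$-module.
\end{hypothesis}

\begin{defn}
Let $V$ be a cover with algebra of rational functions $L$, and let $Z$ be a
component of $\Delta$. Let $v$ run over the extensions of $\ord_Z$ to the
factors of $L$. The \emph{conductor} $c_Z(V)$ is the infimum of the real numbers
$c \geq 1$ such that
\[
v(Pa) \geq -cN
\]
for all $v$, all $a \in L$ integral over $\calO_{S,Z}$, all $N \geq 0$, and all
differential operators $P$ on $\calO_{S,Z}$ of order at most $N$.

For a rational number $\lambda \geq 1$, we say that $V$ is \emph{bounded by
$\lambda\Delta$} if $c_Z(V) \leq \lambda m_Z$ for all $Z$. Since $\calA_V$ is
normal, $V$ is bounded by $\Delta$ if and only if, locally on $S$,
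\begin{equation} \label{eq:bounded}
f^N P(\calA_V) \subseteq \calA_V
\end{equation}
for $f$ an equation of $\Delta$ and $P$ any operator of order at most $N$.
\end{defn}

\begin{defn}
For a series $\varphi = \sum_I \varphi_I h^I$ over $L$, put
\[
v_c(\varphi) = \inf_I \{v(\varphi_I) + c|I|\}.
\]
The series with $v_c > -\infty$ form a ring, on which
$v_c(\varphi\varphi') = v_c(\varphi) + v_c(\varphi')$. (Apply Gauss's lemma for
$c' > c$, then let $c'$ decrease to $c$.) Given coordinates near the generic
point of $Z$, we have $c_Z(V) \leq c$ if and only if $v_c(\tau(a)) \geq 0$ for
all $v$ and all integral $a$.
\end{defn}

\begin{lemma} \label{L:growth}
Suppose that $c \geq 1$ and that $a_1,\dots,a_s$ generate $L$ as a
$k(S)$-algebra. If $v_c(\tau(a_j)) > -\infty$ for all $v$ and $j$, then
$c_Z(V) \leq c$.
\end{lemma}
\begin{proof}
On $\calO_{S,Z}$ we have $v_c \circ \tau \geq 0$. For a uniformizer $z$, we have
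$\tau(z) = z(1+\varphi)$, where $\varphi$ has no constant term and
$v_c(\varphi) \geq c-1 \geq 0$. Hence $v_c(\tau(z^{-1})) \geq -1$, and
$v_c \circ \tau > -\infty$ on all of $L$. Now $v_c \circ \tau$ is a valuation on
a factor of $L$. It is nonnegative on $\calO_{S,Z}$, and so also on the integral
closure.
\end{proof}

\begin{defn}
By Lemma~\ref{L:growth}, boundedness by $\lambda\Delta$ may be checked over
$\overline{k}$, and is preserved by fibre products. It is evidently preserved by
disjoint unions, passage to components, and passage to quotients. The covers
bounded by $\lambda\Delta$ therefore correspond to a quotient of
$\pi_1(S \setminus \Delta)$, which we denote by $\pi_1(S, \lambda\Delta)$.
\end{defn}

\begin{lemma} \label{L:pullback}
Let $\phi: S_1 \to S$ be a morphism of smooth connected varieties whose image is
not contained in $\Delta$. If $V$ is bounded by $\lambda\Delta$, then $\phi^* V$
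is bounded by $\lambda\phi^*\Delta$.
\end{lemma}
\begin{proof}
Let $Z_1$ be a component of $\phi^*\Delta$, of multiplicity $m$. Replace $S$ by
an affine neighborhood of the image of the generic point of $Z_1$, with
coordinates $t$ and an equation $f$ for $\Delta$. Write $\lambda = b/b'$ with
$b,b'$ positive integers. For $a \in \calA_V$, normality gives
$f^{b|I|} (\del^{[I]} a)^{b'} \in \calA_V$. Hence
$v(\phi^* \del^{[I]} a) \geq -\lambda m |I|$ for each $v$ above $Z_1$.

Let $\tau_1$ be a Taylor homomorphism on $S_1$ near the generic point of $Z_1$.
By the chain rule,
\[
\tau_1(\phi^* a) = \sum_I \phi^*(\del^{[I]} a)\,
(\tau_1(\phi^* t) - \phi^* t)^I.
\]
Each $\tau_1(\phi^* t_i) - \phi^* t_i$ has $v_{\lambda m} \geq \lambda m$, so
$v_{\lambda m}(\tau_1(\phi^* a)) \geq 0$. We conclude by Lemma~\ref{L:growth}.
\end{proof}

\subsection{Restriction to curves}
\label{subsec:curves}

\begin{lemma} \label{L:curve}
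Suppose that $k$ is algebraically closed, $S$ is a curve, and $x \in \Delta$.
Then $c_x(V) - 1$ is the largest ramification break, in the upper numbering, of
the Galois closure of $V$ at $x$. (In the unramified case, take this break to
be $0$.)
\end{lemma}
\begin{proof}
By Lemma~\ref{L:growth}, we may assume that $V$ is Galois. We may also assume
that it is ramified at $x$. Let $t$ be a coordinate vanishing at $x$. Choose an
integral element $s \in L$ which is a uniformizer at a point above $x$, and let
$\Gamma$ be the Galois group of $k((s))$ over $k((t))$. Write $t = P(s)$ and
$\tau(s) = s + u(h)$. Then $c_x(V) \leq c$ if and only if $v_c(u) \geq 0$, and
$u$ is the compositional inverse of $Q(T) = P(s+T) - P(s)$.

By Weierstrass preparation, $Q$ is a unit of $k\llbracket s,T \rrbracket$ times
$\prod_{\gamma \in \Gamma} (T - (\gamma s - s))$. Put
\[
\mu = \max_{\gamma \neq 1} v(\gamma s - s), \qquad
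\delta = \sum_{\gamma \neq 1} v(\gamma s - s) = v(Q'(0)).
\]
Then $Q$ maps the open disc $v(T) > \mu$ isomorphically onto the open disc
$v(h) > \mu + \delta$, so $v_{\mu+\delta}(u) \geq 0$.

Conversely, suppose that $v_c(u) \geq 0$. Then $u$ maps the disc $v(h) > c$ into
the disc $v(T) > 0$, and $Q \circ u$ is the identity. So $u$ is injective, its
image is the disc $v(T) > c - \delta$, and $Q$ is injective on this image. The
image thus contains no $\gamma s - s$ with $\gamma \neq 1$, whence
$\mu \leq c - \delta$.

We have shown that $c_x(V) = \mu + \delta$. This is one more than the largest
upper break, by the formula for the Herbrand function in
\cite[Chapter~IV, \S 3, Lemma~3]{serre}.
\end{proof}

\begin{lemma} \label{L:transversal}
Suppose that $k$ is algebraically closed and that $c_Z(V) > c \geq 1$. Then
there is a smooth curve $C \subseteq S$, meeting $Z$ transversally at a smooth
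point $x$ of the support of $\Delta$, such that $c_x(V|_C) > c$.
\end{lemma}
\begin{proof}
Shrink $S$ so that it has coordinates $t$ for which the support of $\Delta$ is
$Z = \{t_1 = 0\}$. There are an integral element $a$, a valuation $v$, and an
integer $N$ with $\min_{|I| = N} v(\del^{[I]} a) < -cN$. For general
$b = (1,b_2,\dots,b_n) \in k^n$, the element
\[
a' = \sum_{|I| = N} b^I \del^{[I]} a
\]
also satisfies $v(a') < -cN$. Let $T^\nu + \sum_j e_j T^{\nu - j}$ be its
characteristic polynomial over $k(S)$. Then $\ord_Z(e_j) < -jcN$ for some $j$.

Choose $x \in Z(k)$ near which $a$ is a section of $\calA_V$ and $e_j$ is a unit
times a power of $t_1$. Let $C$ be the component through $x$ of the inverse
image of the line $\theta \mapsto t(x) + \theta b$. Then
$\del_\theta^{[N]}(a|_C) = a'|_C$. Since $\ord_x(e_j|_C) < -jcN$, some valuation
above $x$ takes a value less than $-cN$ on $a'|_C$.
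\end{proof}

The last three lemmas combine to give the following criterion.

\begin{prop} \label{P:curve criterion}
A cover $V$ is bounded by $\lambda\Delta$ if and only if the following holds.
For every smooth connected curve $C$ over $\overline{k}$, every
$\phi: C \to S$ with image not contained in $\Delta$, and every
$x \in \phi^{-1}(\Delta)$, the upper breaks of $\phi^* V$ at $x$ are at most
$\lambda \mult_x(\phi^*\Delta) - 1$.
\end{prop}

\begin{remark}
In particular, the abelianization of $\pi_1(S,\Delta)$ is the group studied in
\cite{kerz-saito}. Nonabelian groups defined by conditions of this kind on curves
appear in \cite{hiranouchi}.
\end{remark}

\subsection{Coefficient objects}
\label{subsec:coefficients}

\begin{defn}
By a \emph{local system} on $S \setminus \Delta$, we mean a lisse sheaf with
coefficients in an algebraic extension of $\FF_\ell$ or $\QQ_\ell$. It is
\emph{bounded by $\lambda\Delta$} if its monodromy representation factors through
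$\pi_1(S,\lambda\Delta)$. Equivalently, its breaks on curves satisfy the
inequality of Proposition~\ref{P:curve criterion}.
\end{defn}

\begin{lemma} \label{L:Hasse-Arf}
Let $\epsilon > 0$ be rational, and suppose that $\epsilon r m_Z < 1$ for all
$Z$. Then any local system of rank at most $r$ which is bounded by
$(1+\epsilon)\Delta$ is bounded by $\Delta$.
\end{lemma}
\begin{proof}
Otherwise, some finite quotient of the monodromy group defines a cover with
$c_Z > m_Z$. Take $C$ and $x$ as in Lemma~\ref{L:transversal}. The largest break
$b$ of the local system at $x$ then satisfies
\[
m_Z < b + 1 \leq (1+\epsilon) m_Z < m_Z + 1/r.
\]
By the Hasse--Arf theorem \cite[Chapter~1]{katz}, the product of $b$ with its
multiplicity is an integer. That multiplicity is at most $r$, a contradiction.
\end{proof}

\begin{defn}
Suppose that $k$ is finite. We take overconvergent $F$-isocrystals to have
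coefficients in $\overline{\QQ}_p$, as in \cite{companions1}. On a curve, the
$p$-adic local monodromy theorem attaches to such an object, at each boundary
point, a representation of the inertia group with finite image. The
\emph{breaks} of the isocrystal are the upper breaks of this representation.
An overconvergent $F$-isocrystal on $S \setminus \Delta$ is \emph{bounded by
$\lambda\Delta$} if its breaks on all curves over finite extensions of $k$
satisfy the inequality of Proposition~\ref{P:curve criterion}.
\end{defn}

\subsection{The Lefschetz theorems}
\label{subsec:statements}

We can now state the results of the paper, indicating where each is proved.

\begin{hypothesis} \label{H:main}
From here on, let $X$ be a smooth connected projective $k$-variety of dimension
$n \geq 3$, and let $D$ be an effective divisor on $X$. Let $Y$ be a smooth
divisor, with no component contained in $D$, such that
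\[
H = Y - D
\]
is ample. Put $U = X \setminus D$, $U_Y = Y \cap U$, and $D_Y = D|_Y$. We will
see in Lemma~\ref{L:contraction} that $Y$ is connected.
\end{hypothesis}

By Lemma~\ref{L:pullback}, restriction of covers defines a homomorphism
$\iota: \pi_1(Y,D_Y) \to \pi_1(X,D)$.

\begin{theorem}[Extension of covers] \label{T:extension}
There is a continuous homomorphism $\psi: \pi_1(U) \to \pi_1(Y,D_Y)$ such that
both composites
\[
\pi_1(U_Y) \to \pi_1(U) \stackrel{\psi}{\to} \pi_1(Y,D_Y), \qquad
\pi_1(U) \stackrel{\psi}{\to} \pi_1(Y,D_Y) \stackrel{\iota}{\to} \pi_1(X,D)
\]
are the natural projections. In particular, $\psi$ and $\iota$ are surjective,
and every cover or local system on $U_Y$ bounded by $D_Y$ extends to $U$ with
the same monodromy group.
\end{theorem}
\begin{proof}
Proposition~\ref{P:algebraize} gives a functor $\Psi$, from covers of $U_Y$
bounded by $D_Y$ to covers of $U$, with a natural isomorphism
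$\Psi(W)|_{U_Y} \cong W$. Thus $\Psi$ commutes with the fibre functors at a
geometric point of $U_Y$. It is therefore exact, and is induced by a
homomorphism $\psi$ for which the first composite is the projection. The claim
about the second composite is Proposition~\ref{P:recover}.
\end{proof}

\begin{theorem}[Ramification of the extension] \label{T:ramification}
There is a divisor $G$ on $X$, depending only on $X$ and $D$, with the following
property. If $\epsilon > 0$ is rational and $\epsilon(Y-D) - (D+G)$ is ample,
then $\psi$ factors through $\pi_1(X,(1+\epsilon)D)$. In that case we have
surjections
\[
\pi_1(X,(1+\epsilon)D) \twoheadrightarrow \pi_1(Y,D_Y)
\twoheadrightarrow \pi_1(X,D).
\]
\end{theorem}
\begin{proof}
Take $G$ as in Lemma~\ref{L:operators}, and apply Proposition~\ref{P:negativity}.
\end{proof}

\begin{cor}[Equivalence in bounded rank] \label{C:equivalence}
Let $m \geq 1$ be an integer bounding the multiplicities of $D$, and let
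$r \geq 1$ be an integer. Suppose that $Y - D - rm(D+G)$ is ample. Then
restriction is an equivalence from local systems on $U$ of rank at most $r$
bounded by $D$ to local systems on $U_Y$ of rank at most $r$ bounded by $D_Y$.
\end{cor}
\begin{proof}
The functor is fully faithful because $\iota$ is surjective. Since ampleness is
an open condition, Theorem~\ref{T:ramification} applies with some
$\epsilon < 1/(rm)$. Essential surjectivity then follows from
Lemma~\ref{L:Hasse-Arf}.
\end{proof}

\begin{theorem}[Extension of isocrystals] \label{T:isocrystals}
Suppose that $k$ is finite.
\begin{enumerate}
\item[(a)]
Every semisimple overconvergent $F$-isocrystal on $U_Y$ bounded by $D_Y$ is the
restriction of a semisimple overconvergent $F$-isocrystal on $U$.
\item[(b)]
Under the hypothesis of Corollary~\ref{C:equivalence}, restriction is an
equivalence from semisimple overconvergent $F$-isocrystals on $U$ of rank at
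most $r$ bounded by $D$ to those on $U_Y$ of rank at most $r$ bounded by $D_Y$.
\end{enumerate}
\end{theorem}
\begin{proof}
See \S~\ref{subsec:completion}.
\end{proof}

\begin{theorem}[Failure of the exact statement] \label{T:failure}
Take $X = \PP^n_k$ and $D = 3H_\infty$, for $H_\infty$ the hyperplane at
infinity. Let $Y$ be any smooth hypersurface of degree $d \geq 5$ defined over a
finite subfield of $k$. Then $\iota$ is not injective. If $Y$ is defined over
$\FF_p$, then some cover of $U_Y$ bounded by $D_Y$ has no extension to $U$
bounded by $(1 + \frac{1}{15pd})D$.
\end{theorem}
\begin{proof}
See \S~\ref{subsec:example}.
\end{proof}

\begin{remark}
In the setting of Theorem~\ref{T:failure}, Theorem~\ref{T:ramification} allows
$\epsilon = O(1/d)$. Its error term therefore has the correct order of
magnitude as $d \to \infty$.
\end{remark}

\section{Extension along a dilatation}
\label{sec:extension}

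In this section, we construct the functor $\Psi$ used in the proof of
Theorem~\ref{T:extension}.

\subsection{Setup: a modification of $X$}

\begin{construction}
Let $\sigma: \tilde{X} \to X$ be the blowup of the scheme $Y \cap D$, with
exceptional divisor $E$. Local equations $y,f$ for $Y,D$ form a regular
sequence, so $\tilde{X}$ is locally the hypersurface $yT_1 = fT_0$ in
$X \times \PP^1$. Since $Y$ is smooth, each fibre of $E \to Y \cap D$ contains at
most one singular point of $\tilde{X}$. Hence $\tilde{X}$ is normal by Serre's
criterion.

Write $\sigma^* Y = \tilde{Y} + E$ and $\sigma^* D = \tilde{D} + E$. The Cartier
divisors $\tilde{Y} = \{T_0 = 0\}$ and $\tilde{D} = \{T_1 = 0\}$ are disjoint,
and map isomorphically onto $Y$ and $D$. They satisfy
\begin{equation} \label{eq:divisors}
\tilde{Y} = \tilde{D} + \sigma^* H.
\end{equation}
\end{construction}

\begin{lemma} \label{L:contraction}
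There is a morphism from $\tilde{X}$ onto a normal projective variety $X'$ which
restricts to an open immersion on $\tilde{X} \setminus \tilde{D}$, and which
carries $\tilde{Y}$ to an ample Cartier divisor. In particular, $Y$ is connected.
\end{lemma}
\begin{proof}
By \eqref{eq:divisors}, the base locus of a large multiple of $\tilde{Y}$ lies in
$\tilde{Y} \cap \tilde{D} = \emptyset$. Let $\tilde{X} \to X'$ be the Stein
factorization of the resulting morphism. It contracts exactly the curves $C$
with $\tilde{Y} \cdot C = 0$.

Suppose that $C$ is not contained in $\tilde{D}$. If $\sigma(C)$ is a curve,
then $\tilde{Y} \cdot C \geq \sigma^* H \cdot C > 0$. If $\sigma(C)$ is a point,
then $C$ is a fibre of $E$, and again $\tilde{Y} \cdot C > 0$. So only curves in
$\tilde{D}$ are contracted, and the first claim follows from Zariski's main
theorem. Finally, an ample divisor on a normal projective variety of dimension at
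least $2$ is connected.
\end{proof}

\begin{notation} \label{N:charts}
We regard $U$ as an open subscheme of $X'$, and $Y \cong \tilde{Y}$ as a divisor
on $X'$. Let $\gothX$ be the formal completion of $X'$ along $Y$.

By a \emph{chart}, we mean an affine open $X_0 \subseteq X$ meeting $Y$, with
coordinates $(x_1,\dots,x_{n-1},y)$ such that $y$ is an equation for $Y$, and
with an equation $f$ for $D$. Put $Y_0 = Y \cap X_0$ and $O = \calO(Y_0)$, and
let $\overline{f} \in O$ be the image of $f$. The map
$a \mapsto \sum_i (\del_y^{[i]} a)|_Y\, y^i$ identifies the $y$-adic completion
of $\calO(X_0)$ with $O\llbracket y \rrbracket$. The operators $\del_x^{[J]}$
act on this ring coefficientwise. Define
\[
R = O\llbracket y/\overline{f} \rrbracket \subseteq
O[1/\overline{f}]\llbracket y \rrbracket.
\]
\end{notation}

\begin{lemma}
In any chart, $f/\overline{f}$ is a unit of $R$, and $\calO_\gothX(Y_0) = R$.
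\end{lemma}
\begin{proof}
We have $f \in \overline{f} + yO\llbracket y \rrbracket$, so
$f/\overline{f} \in 1 + (y/\overline{f})R$. The part of
$\tilde{X} \setminus \tilde{D}$ above $X_0$ has coordinate ring
$\calO(X_0)[w]/(fw - y)$, in which $w$ is an equation for $\tilde{Y}$. This ring
maps to $R$. The map sends $w$ to a unit multiple of $y/\overline{f}$ and is an
isomorphism modulo $w$, so it identifies $R$ with the $w$-adic completion.
\end{proof}

\subsection{The formal extension}

\begin{hypothesis}
For the rest of this section, let $W$ be a cover of $U_Y$ bounded by $D_Y$. Put
$\calB = \calA_W$, and in a chart put $B = \calB(Y_0)$.
\end{hypothesis}

\begin{defn}
The cover $W$ lifts uniquely to a finite \'etale cover of the formal completion
of $U$ along $U_Y$. Let $\calW$ be the direct image of its structure sheaf on
the topological space $Y$. In a chart,
$\calW(Y_0) = B[1/\overline{f}]\llbracket y \rrbracket$. Differential operators
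on $X$ act on $\calW$.

Let $\gothB \subseteq \calW$ be the subsheaf of sections $b$ such that, locally,
\[
(Pb)|_Y \in \calB(ND_Y)
\]
for every $N \geq 0$ and every differential operator $P$ on $X$ of order at most
$N$. This definition involves no choice of chart, and is functorial in $W$.
\end{defn}

The next lemma is the point at which the bound on ramification is used.

\begin{lemma} \label{L:formal}
In any chart, the following hold.
\begin{enumerate}
\item[(a)]
We have $\gothB(Y_0) = B\llbracket y/\overline{f} \rrbracket = B \otimes_O R$.
\item[(b)]
If $P$ is a differential operator on $X_0$ of order at most $N$, then $f^N P$
preserves $\gothB(Y_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\del_x^{[J]}(\overline{f}^{\,-i}) \in \overline{f}^{\,-i-|J|} O$. By
\eqref{eq:bounded} and the Leibniz rule, it follows that
\begin{equation} \label{eq:shift}
\del_x^{[J]}(\overline{f}^{\,-i} B) \subseteq \overline{f}^{\,-i-|J|} B.
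\end{equation}
For $b = \sum_i b_i y^i \in \calW(Y_0)$, we have
$(\del_x^{[J]} \del_y^{[i]} b)|_Y = \del_x^{[J]} b_i$. Thus $b \in \gothB(Y_0)$
if and only if $\del_x^{[J]} b_i \in \overline{f}^{\,-i-|J|} B$ for all $i$ and
$J$. By \eqref{eq:shift}, this is equivalent to having
$b_i \in \overline{f}^{\,-i} B$ for all $i$. This proves the first equality in
(a), and the second holds because $B$ is finite over $O$.

The conditions $b_i \in \overline{f}^{\,-i} B$ are preserved by
$\overline{f}^{\,|J|+j} \del_x^{[J]} \del_y^{[j]}$, again by \eqref{eq:shift}.
Since $f/\overline{f}$ is a unit of $R$, this proves (b).
\end{proof}

\begin{cor} \label{C:formal}
The sheaf $\gothB$ is a reflexive coherent $\calO_\gothX$-algebra. A local
equation of $Y$ in $\gothX$ is a nonzerodivisor on $\gothB$, with quotient
$\calB$. In a chart, the ring $\gothB(Y_0)$ is normal, and $\gothB(Y_0)[1/f]$ is
finite \'etale over $R[1/f]$.
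\end{cor}
\begin{proof}
By Lemma~\ref{L:formal}(a), $\gothB(Y_0)$ is a power series ring over the normal
ring $B$. It is also the base change of $B$ along the flat map $O \to R$. All of
the assertions follow.
\end{proof}

\subsection{Algebraization}

We use the following form of Grothendieck's comparison and existence theorems.
It applies because $Y$ is an ample Cartier divisor on the normal projective
variety $X'$.

\begin{theorem}[Grothendieck] \label{T:Grothendieck}
Denote completion along $Y$ by a hat.
\begin{enumerate}
\item[(a)]
If $\calF,\calG$ are coherent sheaves on $X'$ and $\calG$ is reflexive, then
$\Hom(\calF,\calG) \to \Hom(\hat{\calF},\hat{\calG})$ is bijective.
\item[(b)]
Let $\mathfrak{F}$ be a coherent sheaf on $\gothX$ on which the local equations
of $Y$ are nonzerodivisors. Suppose that $\mathfrak{F}|_Y$ has depth at least $2$
at all closed points. Then $\mathfrak{F}$ is the completion of a coherent sheaf
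on $X'$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (a), apply \cite[Expos\'e~XII, \S 2]{sga2} to
$\mathcal{H}om(\calF,\calG)$, which has depth at least $2$ at closed points. For
(b), see \cite[Expos\'e~XII, Th\'eor\`eme~3.1]{sga2}.
\end{proof}

\begin{prop} \label{P:algebraize}
There is a reflexive coherent $\calO_{X'}$-algebra $\calA'$, functorial in $W$,
whose completion is $\gothB$. Its restriction to $U$ defines a finite \'etale
cover $\Psi(W)$, and $\Psi(W)|_{U_Y} \cong W$ naturally in $W$.
\end{prop}
\begin{proof}
Since $\calB$ is normal and $\dim Y \geq 2$, the sheaf $\calB$ has depth at
least $2$ at closed points. By Corollary~\ref{C:formal} and
Theorem~\ref{T:Grothendieck}(b), $\gothB$ is the completion of a coherent sheaf
$\calA'$. Completion commutes with duals, so we may replace $\calA'$ by its
double dual. By Theorem~\ref{T:Grothendieck}(a), the multiplication and the unit
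of $\gothB$ algebraize uniquely, as do the maps induced by morphisms of covers.
Identities among these maps can be checked after completion. Thus $\calA'$ is a
commutative algebra, functorial in $W$, with $\calA'|_Y = \calB$.

Let $T \subseteq X'$ be the closed set over which $\calA'$ is not finite
\'etale. For a closed point $\xi \in Y$, Corollary~\ref{C:formal} and faithfully
flat descent show that $T$ misses $\Spec \calO_{X',\xi}[1/f]$. Consequently, no
irreducible component of $T$ meets both $U$ and $Y$. Every component of positive
dimension meets the ample divisor $Y$, so $T \cap U$ is finite. By
Zariski--Nagata purity, the finite \'etale algebra $\calA'|_{U \setminus T}$
extends to a finite \'etale algebra on $U$. This extension equals $\calA'|_U$,
since both are reflexive.
\end{proof}

\begin{prop} \label{P:recover}
If $V$ is a cover of $U$ bounded by $D$, then there is a natural isomorphism
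$\Psi(V|_{U_Y}) \cong V$ which restricts to the identity over $U_Y$.
\end{prop}
\begin{proof}
Put $W = V|_{U_Y}$, and let $\calA''$ be the integral closure of $\calO_{X'}$ in
$V$. The completion of $V$ along $W$ is the \'etale lift of $W$, so in a chart
there is a canonical map from $A = \calA_V(X_0)$ to $\calW(Y_0)$. By
\eqref{eq:bounded}, its image lies in $\gothB(Y_0)$. We get a map
\[
A \otimes_{\calO(X_0)} R[1/f] \to \gothB(Y_0)[1/f]
\]
of finite \'etale $R[1/f]$-algebras. It is an isomorphism modulo
$y/\overline{f}$. Since $\Spec R[1/f]$ is connected, it is an isomorphism.

The rings $\hat{\calA}''(Y_0)$ and $\gothB(Y_0)$ are finite and torsion-free over
$R$. Both are normal, the first by excellence and the second by
Corollary~\ref{C:formal}. Hence both are the integral closure of $R$ in the
algebra above. These identifications respect the embeddings into $\calW$, so
they glue to an isomorphism $\hat{\calA}'' \cong \gothB$. By
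Theorem~\ref{T:Grothendieck}(a), $\calA'' \cong \calA'$.
\end{proof}

For general $W$, we retain the following substitute for \eqref{eq:bounded}.

\begin{lemma} \label{L:near Y}
Put $V = \Psi(W)$. In a chart, let $a \in \calA_V(X_0)$ and let $P$ be a
differential operator of order at most $N$. Then $f^N P a$ is integral over
$\calO_{X',\xi}$ for every closed point $\xi \in Y_0$.
\end{lemma}
\begin{proof}
The image of $a$ in $\gothB(Y_0)[1/f] \subseteq \calW(Y_0)$ is integral over $R$,
so it lies in the normal ring $\gothB(Y_0)$. The map from functions on $V$ to
$\calW$ commutes with differential operators. By Lemma~\ref{L:formal}(b), the
image of $f^N Pa$ also lies in $\gothB(Y_0)$. So the element
$f^N Pa \in \calA'_\xi[1/f]$ belongs to the completion of $\calA'_\xi$, and hence
to $\calA'_\xi$ by faithful flatness.
\end{proof}

\section{Ramification of the extension}
\label{sec:ramification}

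Lemma~\ref{L:near Y} controls Taylor coefficients along every divisor of
$\tilde{X}$ outside $\tilde{D}$. In this section, we deduce a bound along
$\tilde{D}$, and then show that it cannot be substantially improved.

\subsection{Global differential operators}

\begin{lemma} \label{L:operators}
There exist an ample effective divisor $G$ on $X$, having no component in common
with $D$, and coordinates $t$ on $X \setminus G$, with the following property.
For any local equation $g$ of $G$, any integer $b \geq 0$, and any $I$, the
operator $g^{b+|I|} \circ \del_t^{[I]} \circ g^{-b}$ is regular.
\end{lemma}
\begin{proof}
By the Chinese remainder theorem, there are rational functions $t$ which are
coordinates at the generic points of $X$ and $D$. By prime avoidance, they are
coordinates outside an ample effective divisor $G_1$ containing no component of
$D$.

Cover $X$ by finitely many affine opens $\Spec R_0$, each with coordinates $s$
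and an equation $g_1$ for $G_1$. Let $u$ denote the Taylor variables for $s$. The
Taylor variables $h$ for $t$ are related to them by
\[
h = \tau_s(t) - t = Mu + (\text{terms of degree at least $2$}).
\]
Choose $e \geq 0$, uniformly over the opens, so that $g_1^e t$ and $g_1^e M^{-1}$
have entries in $R_0$. The coefficient of $u^J$ in $h$ then has entries in
$g_1^{-e-|J|} R_0$.

Substitute $u = g_1^{2e+2} u'$ and $h = g_1^{3e+2} h'$. Since
$(2e+2)(|J|-1) \geq 2e + |J|$ for $|J| \geq 2$, we obtain
\[
g_1^e M^{-1} h' = u' + (\text{terms of degree at least $2$ over $R_0$}).
\]
Hence $u'$ is given by power series in $h'$ over $R_0$ without constant term.
Now compare coefficients of $(h')^I$ in the identity
$\tau_t(a) = \sum_J (\del_s^{[J]} a) u^J$. We find that
$g_1^{(3e+2)|I|} \del_t^{[I]}$ is an $R_0$-linear combination of the operators
$g_1^{|J|} \del_s^{[J]}$ with $|J| \leq |I|$. By the Leibniz rule, these remain
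regular after conjugation by any power of $g_1$. We may thus take
$G = (3e+2)G_1$.
\end{proof}

\subsection{A negativity argument}

\begin{prop} \label{P:negativity}
Take $G$ as in Lemma~\ref{L:operators}. Let $\epsilon > 0$ be rational, and
suppose that $\epsilon H - (D+G)$ is ample. Then for every cover $W$ of $U_Y$
bounded by $D_Y$, the cover $\Psi(W)$ is bounded by $(1+\epsilon)D$.
\end{prop}
\begin{proof}
Let $V$ be a component of $\Psi(W)$, and let $\tilde{V}$ be the normalization of
$\tilde{X}$ in $V$. We use the same symbols for Cartier divisors on $X$ or
$\tilde{X}$ and for their pullbacks to $\tilde{V}$. Since $X \setminus G$ is
affine, $k(V)$ is generated over $k(X)$ by finitely many global sections of
$\calA_V(bG)$, for some $b$. Fix one such section $a$. Take $I$ with
$\del_t^{[I]} a \neq 0$, put $N = |I|$, and consider the Cartier divisor
\[
\Theta = \divisor(\del_t^{[I]} a) + N(D+G) + bG
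\]
on $\tilde{V}$.

We first check that $\Theta$ has nonnegative multiplicity along any prime divisor
$\Gamma$ not contained in $\tilde{D}$. The image of $\Gamma$ in $X'$ is a divisor,
so it contains a closed point $\xi$ of the ample divisor $Y$. In a chart around
$\xi$ on which $G$ has an equation $g$, Lemma~\ref{L:operators} gives
\[
f^N g^{N+b} \del_t^{[I]} a = f^N P(g^b a)
\]
with $P$ regular of order at most $N$. The left side is a local equation for
$\Theta$, and the right side is integral over $\calO_{X',\xi}$ by
Lemma~\ref{L:near Y}. This proves the claim.

Let $\mu \geq 0$ be the least rational number for which $\Theta + \mu\tilde{D}$
is effective. If $\mu > 0$, then some prime divisor $\Gamma \subseteq \tilde{D}$
of $\tilde{V}$ does not occur in $\Theta + \mu\tilde{D}$. The map $\Gamma \to X$
is finite, so $H|_\Gamma$ is ample. Since $\Gamma$ is disjoint from $\tilde{Y}$,
\eqref{eq:divisors} gives $\calO(\tilde{D})|_\Gamma \cong \calO(-H)|_\Gamma$.
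Therefore
\begin{align*}
0 &\leq (\Theta + \mu\tilde{D}) \cdot H^{n-2} \cdot \Gamma \\
&= (N(D+G) + bG - \mu H) \cdot H^{n-2} \cdot \Gamma \\
&\leq (\epsilon N - \mu)\, H^{n-1} \cdot \Gamma
+ b\, G \cdot H^{n-2} \cdot \Gamma.
\end{align*}
There are only finitely many possibilities for $\Gamma$. In all cases, we
conclude that $\mu \leq \epsilon N + \kappa$ for a constant $\kappa$ independent
of $I$.

Finally, let $Z$ be a component of $D$. Near its generic point, $\sigma$ is an
isomorphism, $\tilde{D} = D$, and $G = 0$. For each valuation $v$ of $k(V)$ above
$Z$, we thus have
\[
v(\del_t^{[I]} a) \geq -(N + \mu) m_Z \geq -(1+\epsilon) m_Z |I| - \kappa m_Z.
\]
By Lemma~\ref{L:growth}, $c_Z(V) \leq (1+\epsilon) m_Z$.
\end{proof}

\subsection{Necessity of the error term}
\label{subsec:example}

We now prove Theorem~\ref{T:failure}. The example is built on the Lang isogeny of
$\AAA^n$, which induces the $q$-power Frobenius on $H_\infty$. On this cover the
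equation of $Y$ has an approximate $q$-th root. That root is slightly smaller on
$Y$ than it is at a general point at infinity.

\begin{construction}
Take $X, D, Y$ as in Theorem~\ref{T:failure}, so that $U = \AAA^n_k$. Choose a
power $q \geq 5d$ of $p$ such that $U_Y$ has an equation
$F \in k[x_1,\dots,x_n]$ of degree $d$ with coefficients in $\FF_q$. Choose
$e \in \{q+2, q+3\}$ prime to $p$. Define a cover $V$ of $U$ by
\[
u_i^q - u_i = x_i \quad (i = 1,\dots,n), \qquad
z^p - z = Q(u), \qquad \text{where } Q(u) = F(u)^5 u_1^{e-5d}.
\]
Note that $Q$ has degree $e$.
\end{construction}

\begin{lemma} \label{L:lower}
The cover $V$ is not bounded by $\lambda D$ for any $\lambda < 1 + \frac{1}{3q}$.
\end{lemma}
\begin{proof}
We may work over $\overline{k}$. Let $F_d$ be the leading form of $F$. Since
$d + 1 < q$, there is a point $b \in \FF_q^n$ with $b_1 F_d(b) \neq 0$. Over the
line $x = b\theta$, a component of $V$ is given by
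\[
u = bs, \qquad s^q - s = \theta, \qquad z^p - z = Q(bs).
\]
The polynomial $Q(bs)$ has degree $e$, which is prime to $p$. So the last
extension has break $e$ at $s = \infty$.

The extension $s^q - s = \theta$ has the single break $1$ at infinity, so its
Herbrand function sends $e$ to $1 + (e-1)/q \geq 2 + 1/q$. The restriction of $V$
to the line therefore has conductor at least $3 + 1/q$, by Lemma~\ref{L:curve}.
Since $D$ meets the line with multiplicity $3$, the claim follows from
Lemma~\ref{L:pullback}.
\end{proof}

\begin{lemma} \label{L:upper}
The cover $V|_{U_Y}$ is bounded by $D_Y$, and $V$ is bounded by $4H_\infty$.
\end{lemma}
\begin{proof}
Let $Z$ be a component of $H_\infty|_Y$, of multiplicity $m$, and let $v$ be a
valuation of $V|_{U_Y}$ above $Z$. Put $c = 3m$ and $\beta = m/q$. Then
$v(x_i) \geq -q\beta$ and $v(u_i) \geq -\beta$. For a function $a$, write
$\eta(a) = \tau(a) - a$, using coordinates on $Y$ near the generic point of $Z$.
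The defining equations of $V$ give
\begin{equation} \label{eq:increments}
\eta(u_i) = -\sum_{j \geq 0} \eta(x_i)^{q^j}, \qquad
\eta(z) = -\sum_{j \geq 0} \eta(Q(u))^{p^j}.
\end{equation}
Since $v(\del^{[I]} x_i) \geq -m - |I|$, we have
$v_c(\eta(x_i)) \geq c - m - 1 \geq q\beta$. Hence $v_c(\eta(u_i)) \geq q\beta$
as well.

On $Y$ we have $F(u_1^q - u_1,\dots,u_n^q - u_n) = 0$. Because $F$ has
coefficients in $\FF_q$, the left side is $F(u)^q$ plus a polynomial in $u$ of
degree at most $(d-1)q + 1$. It follows that
\[
v(F(u)) \geq -(d - 1 + 1/q)\beta \geq -(d - 1/2)\beta.
\]
Each first partial derivative of $Q$ is $F^4$ times a polynomial of degree at most
$e - 1 - 4d$. Its value at $u$ therefore has valuation at least
$-(e-3)\beta \geq -q\beta$. Each divided derivative of $Q$ of order $j \geq 2$ has
degree at most $e - 2 \leq jq$, so its value has valuation at least $-jq\beta$.
Expanding $Q(u + \eta(u))$, we obtain $v_c(\eta(Q(u))) \geq 0$. Then
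$v_c(\eta(z)) \geq 0$ by \eqref{eq:increments}. By Lemma~\ref{L:growth}, the
conductor along $Z$ is at most $3m$.

For the second claim, repeat the computation on $X$ with $Z = H_\infty$, $m = 1$,
and $c = 4$. Now $v_c(\eta(u_i)) \geq 2q\beta$, and every divided derivative of
$Q$ of positive order has degree at most $e - 1 \leq 2q$. Again
$v_c(\eta(z)) \geq 0$, and Lemma~\ref{L:growth} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:failure}]
By Lemma~\ref{L:upper}, $W = V|_{U_Y}$ is bounded by $D_Y$. Suppose that $W$ has an
extension $V_1$ bounded by $\lambda D$, with $\lambda < 1 + \frac{1}{3q}$. Both $V$
and $V_1$ are then bounded by $4H_\infty$. Since $d \geq 5$, we may apply
Proposition~\ref{P:recover} with $4H_\infty$ in place of $D$. This gives
$V \cong V_1$, contrary to Lemma~\ref{L:lower}.

Taking $\lambda = 1$, we see that the surjection $\iota$ is not an isomorphism. If
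$Y$ is defined over $\FF_p$, we can choose $q < 5pd$, which gives the last
assertion.
\end{proof}

\section{Overconvergent $F$-isocrystals}
\label{sec:isocrystals}

In this section, we prove Theorem~\ref{T:isocrystals}. Semistable reduction
\cite{kedlaya-part4} enters here, as an ingredient in the theory of companions.

\subsection{Companions}

\begin{hypothesis}
Throughout this section, assume that $k$ is finite, and fix an identification of
the algebraic closures of $\QQ$ in $\overline{\QQ}_\ell$ and $\overline{\QQ}_p$.
By an \emph{object} on a smooth connected $k$-variety, we mean either a lisse
$\overline{\QQ}_\ell$-sheaf or an overconvergent $F$-isocrystal. Two objects are
\emph{companions} if their characteristic polynomials of Frobenius have algebraic
coefficients and agree at every closed point.
\end{hypothesis}

\begin{theorem} \label{T:companions}
On a smooth connected $k$-variety, the following hold.
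\begin{enumerate}
\item[(a)]
Every irreducible overconvergent $F$-isocrystal has a twist, by a constant object
of rank $1$, whose determinant has finite order.
\item[(b)]
An irreducible object of either kind with determinant of finite order has a
companion of the other kind, which is again irreducible with determinant of
finite order.
\item[(c)]
Two objects of the same kind with the same characteristic polynomials of
Frobenius have isomorphic semisimplifications.
\item[(d)]
On a curve, companions have equal Swan conductors at each boundary point.
\end{enumerate}
\end{theorem}
\begin{proof}
For (a), (c), and (d), see \cite[\S\S 2--3]{companions1}. Assertion (b) rests on
work of Lafforgue \cite{lafforgue}, Abe \cite{abe}, Abe and Esnault
\cite{abe-esnault}, and Kedlaya \cite{companions1, companions2}; see
\cite[Theorem~0.1.1]{companions2}. That reference works with Weil sheaves, but an
irreducible Weil sheaf with determinant of finite order is \'etale
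\cite[\S 1.3]{weil2}.
\end{proof}

\begin{lemma} \label{L:same breaks}
If one of two companions on $S \setminus \Delta$ is bounded by $\lambda\Delta$,
then so is the other.
\end{lemma}
\begin{proof}
It suffices to show that companions on a curve have the same breaks at a rational
boundary point $x$. Let $b = i/j$ with $i,j$ positive integers prime to $p$. Push
forward an Artin--Schreier character of $\mathbb{G}_m$ with break $i$ at $0$
along the $j$-th power map. Then pull back along a rational function which is a
uniformizer at $x$. On a punctured neighborhood of $x$, this gives a
representation of the fundamental group with finite image, of rank $j$, all of
whose breaks at $x$ equal $b$. It defines a pair of companions, one of each kind.

Suppose that an object has breaks $b_1,\dots,b_r$ at $x$, all different from $b$.
Its tensor product with this representation has Swan conductor
$j \sum_\nu \max\{b_\nu, b\}$. By Theorem~\ref{T:companions}(d), the functions
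$b \mapsto \sum_\nu \max\{b_\nu, b\}$ attached to two companions agree on a dense
subset of $(0,+\infty)$. They are continuous, and they determine the $b_\nu$.
\end{proof}

\subsection{Completion of the proof}
\label{subsec:completion}

\begin{proof}[Proof of Theorem~\ref{T:isocrystals}]
For (a), it suffices to extend an irreducible isocrystal $\calF$ on $U_Y$ bounded
by $D_Y$. After a constant twist, its determinant has finite order. By
Lemma~\ref{L:same breaks}, its $\ell$-adic companion is a representation $\rho$ of
$\pi_1(Y,D_Y)$. The representation $\rho \circ \psi$ of $\pi_1(U)$ has the same
image as $\rho$, so it is irreducible with determinant of finite order. Let
$\calE$ be its crystalline companion. Then $\calE|_{U_Y}$ and $\calF$ have the
same characteristic polynomials of Frobenius. Since $\calF$ is irreducible, they
are isomorphic by Theorem~\ref{T:companions}(c).

In the situation of (b), suppose that $\calF$ has rank at most $r$. The proof of
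Corollary~\ref{C:equivalence} shows that $\rho \circ \psi$ is bounded by $D$.
Hence so is $\calE$, by Lemma~\ref{L:same breaks}. This gives essential
surjectivity.

For full faithfulness on semisimple objects, we must check that irreducible
isocrystals bounded by $D$ remain irreducible on $U_Y$, and that nonisomorphic
ones remain nonisomorphic. Let $\calE_1$ be such an isocrystal, twisted to have
determinant of finite order. Its companion $\rho_1$ factors through $\pi_1(X,D)$,
onto which $\pi_1(U_Y)$ surjects by Theorem~\ref{T:extension}. So $\rho_1|_{U_Y}$
is irreducible. By Theorem~\ref{T:companions}(b,c), so is $\calE_1|_{U_Y}$.

Let $\calE_2$ be another irreducible isocrystal bounded by $D$, with
$\calE_2|_{U_Y} \cong \calE_1|_{U_Y}$. Some constant twist of $\calE_2$ has
determinant of finite order. Comparing determinants on $U_Y$, we see that the
twisting object has finite order, and hence so does $\det \calE_2$. The companion
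$\rho_2$ of $\calE_2$ factors through $\pi_1(X,D)$ and is isomorphic to $\rho_1$
on $\pi_1(U_Y)$. Therefore $\rho_2 \cong \rho_1$, and $\calE_2 \cong \calE_1$ by
Theorem~\ref{T:companions}(c).
\end{proof}

\appendix

\section{Appendix}

\subsection{Hypotheses that remain}

Our results leave two restrictions in place. We record where each one enters.
\begin{itemize}
\item
Theorem~\ref{T:isocrystals} is proved only for semisimple objects over a finite
field, because it passes through companions. One would like to carry out the
construction of Section~\ref{sec:extension} directly for isocrystals over any
perfect field. What we lack is an analogue of the integral closure $\calB$, that
is, a canonical coherent model along $D_Y$. Semistable reduction supplies such a
model only on an alteration of $Y$.
\item
We assume that $X$ and $Y$ are smooth along $D$, although $D$ itself is arbitrary.
This is used in Notation~\ref{N:charts} to obtain local retractions of $\gothX$
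onto $Y$, on which the coherence of $\gothB$ depends. We have not treated singular
compactifications.
\end{itemize}

\end{document}
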